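\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cW}{\mathcal W}
\newcommand{\ii}{\mathrm i}\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{^{\mathrm{vir}}}\newcommand{\odd}{\ \mathrm{odd}}
\newcommand{\ep}{\epsilon}\newcommand{\Si}{\Sigma}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\begin{document}
\title{A proof of the real topological vertex formula}
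\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute, in all genera, the real Gromov-Witten invariants of smooth toric Calabi-Yau threefolds whose real structure acts nontrivially on the toric graph. The answer is the real topological vertex formula conjectured by Krefl, Pasquetti and Walcher, with all signs determined. It extends the gluing theorem of Li, Liu, Liu and Zhou from complex to real curves, and it covers local $\PP^2$ with complex conjugation.
\end{abstract}
\maketitle

\section{Introduction}

Krefl, Pasquetti and Walcher \cite{KPW}, building on \cite{BFM,KW}, proposed a way to count real curves in a toric Calabi-Yau threefold $X$ with an anti-holomorphic involution $\phi$ that moves the toric graph. Their proposal has three parts.
\begin{enumerate}
\item[P1.] The involution acts on the graph by a half-turn or a reflection. The real partition function is a sum over symmetric labelings of the edges by partitions. A conjugate pair of vertices contributes one copy of the topological vertex $\cW$ of \cite{AKMV}.
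\item[P2.] A vertex fixed by $\phi$ contributes a new amplitude, the \emph{real vertex}, of the form $\sum_\eta\pm s_{\lambda/\eta}(q^{\nu+\rho})$.
\item[P3.] Invariant edges carry signs that depend on the shapes of their partitions. A global rule ties these signs to each other and to those in P2.
\end{enumerate}

For complex curves, Li, Liu, Liu and Zhou \cite{LLLZ} proved the gluing algorithm and evaluated the vertex, and \cite{MOOP} identified their answer with $\cW$. That theory is the real theory of $X\sqcup\overline X$. Here we prove P1--P3, which concern connected threefolds, for the real Gromov-Witten invariants of Georgieva and Zinger \cite{GZ1}. The results are the following.
\begin{enumerate}
\item[R1.] The orientations of \cite{GZ1} can be normalized so that all conjugate pairs of components and nodes behave as in the complex theory ({\bf Proposition \ref{orient}}).
\item[R2.] The real covers of an invariant $(-1,-1)$-curve are determined by independence of the torus weights ({\bf Proposition \ref{crosscap}}). This settles half-turns.
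\item[R3.] For a reflection, a circle-invariant real map can be cut into a complex upper half and a real middle piece, compatibly with virtual classes ({\bf Proposition \ref{cut}}).
\item[R4.] We evaluate all middle pieces ({\bf Section \ref{sec:middle}}).
\item[R5.] The real vertex formula holds in every genus and in every class for which localization defines the invariants ({\bf Theorem \ref{main}}).
\end{enumerate}
For local $\PP^2$ with complex conjugation, R5 gives the formula predicted in \cite{KW} and \cite[(3.31)]{KPW}:
\begin{equation}\label{P2}
Z=\sum_{\lambda,\mu}(-1)^{|\lambda|+\mathsf n(\mu)}Q^{2|\lambda|+|\mu|}\,
q^{-\frac32\kappa_\lambda+\frac14\kappa_\mu}\,\cW_{\lambda\emptyset\mu}\sum_\eta s_{\lambda/\eta}(q^\rho).
\end{equation}

The difficulty lies in reflections. Only a circle commutes with $\phi$. It has a zero weight at each real vertex, and its invariant curves move in families, so the usual sum over graphs is not available. Cutting restores the two-dimensional torus on the upper half. The gluing then becomes intersection theory on a toric surface, and the global sign rule comes from a linear relation in its homology ({\bf Corollary \ref{relation}}).

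The closest rigorous results we know are the evaluation of real local curves, including the conifold, by Georgieva and Ionel \cite{GI}, and the localization formulae for projective spaces in \cite{GZ2}. Localization on toric orientifolds was used, with signs chosen on physical grounds, in \cite{DFM,BFM,Wal,KW}. Our main input is the formula for three-partition Hodge integrals of \cite{LLLZ}, whose use of weight independence is also the model for R2. Complex $\CC^*$-invariant maps were decomposed along quotients of the target in \cite{MM}.

Like \cite{KPW}, we do not treat involutions that act trivially on the graph. Some of them act nontrivially for another choice of torus. This is so for complex conjugation on the conifold and on local $\PP^2$, $\PP^1\times\PP^1$ and $\mathbb F_1$. For the others we prove nothing.

Section \ref{sec:pre} recalls the complex theory, and Section \ref{sec:toric} describes real structures. Section \ref{sec:def} contains R1 and the statement of the main theorem. R2, R3 and R4 occupy Sections \ref{sec:half}, \ref{sec:cut} and \ref{sec:middle}. Section \ref{sec:comb} completes the proof and gives examples.

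\section{Definitions and Previous Results}\label{sec:pre}

\subsection{Partitions and Schur Functions}
For a partition $\nu$, let $\nu^t$ be its transpose and $r(\nu)$ its number of diagonal boxes. Put $\kappa_\nu=\sum_j\nu_j(\nu_j-2j+1)$ and $\mathsf n(\nu)=\sum_j(j-1)\nu_j$. We write $s_\nu$ for Schur functions, $p_n$ for power sums and $\langle\ ,\ \rangle$ for the Hall pairing. For $\ep=\pm1$ we have \cite[I.5, Examples 4, 6, 9]{Mac}
\begin{align}
\sum_\nu s_\nu&=\exp\Bigl(\sum_{n\odd}\frac{p_n}n+\sum_n\frac{p_n^2}{2n}\Bigr),\label{L1}\\
\sum_\nu\ep^{|\nu|}(-1)^{\mathsf n(\nu)}s_\nu&=\exp\Bigl(\sum_{n\odd}\frac{\ep p_n+p_{2n}}n+\sum_n\frac{(-1)^np_n^2}{2n}\Bigr),\label{L2}\\
B_\ep:=\sum_{\nu=\nu^t}\ep^{|\nu|}(-1)^{\frac{|\nu|-r(\nu)}2}s_\nu&=\exp\Bigl(\sum_{n\odd}\frac{\ep p_n}n-\sum_n\frac{p_n^2}{2n}\Bigr).\label{L3}
\end{align}

The genus variable is $u$. We set $\hbar=\ii u$, $q=e^\hbar$ and $[n]=q^{n/2}-q^{-n/2}$. The argument $q^{\nu+\rho}$ means $p_n=\sum_{j\ge1}q^{n(\nu_j-j+1/2)}$, summed to a rational function. Thus $p_n(q^\rho)=1/[n]$.

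\begin{defi}
The \emph{topological vertex} and the two \emph{real vertices} are
\begin{gather*}
\cW_{\lambda\nu\mu}=q^{\kappa_\mu/2}s_\nu(q^\rho)\sum_\eta s_{\lambda/\eta}(q^{\nu^t+\rho})\,s_{\mu^t/\eta}(q^{\nu+\rho}),\\
\cR^+_{\lambda\nu}=\sum_\eta s_{\lambda/\eta}(q^{\nu+\rho}),\qquad
\cR^-_{\lambda\nu}=\sum_\eta(-1)^{|\lambda|-|\eta|}s_{\lambda^t/\eta}(q^{\nu+\rho}).
\end{gather*}
\end{defi}

\subsection{Three-Partition Hodge Integrals}
Let $w_1+w_2+w_3=0$ and $w_4=w_1$. Put
$$D_n(w_1,w_2)=\frac{\prod_{c=1}^{n-1}(nw_2+cw_1)}{(n-1)!\,w_1^{n-1}}.$$
For a triple of partitions $\vec\mu$ with $\ell>0$ parts in all, define
$$H_{g,\vec\mu}=\prod_{a,j}D_{\mu^a_j}(w_a,w_{a+1})\int_{\overline\cM_{g,\ell}}
\frac{\prod_{a=1}^3\Lambda_g^\vee(w_a)\,w_a^{\ell-1}}{\prod_{a,j}w_a(w_a-\mu^a_j\psi^a_j)}.$$
Here $\Lambda_g^\vee(w)=w^g-\lambda_1w^{g-1}+\cdots$, and unstable integrals have their usual values. This is homogeneous of degree zero in the weights. Let
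$$\mathbf H=\exp\sum_{g,\vec\mu}\frac{u^{2g-2+\ell}}{|\mathrm{Aut}\,\vec\mu|}H_{g,\vec\mu}\,x^1_{\mu^1}x^2_{\mu^2}x^3_{\mu^3}.$$

\begin{theo}[\cite{LLLZ,MOOP}]\label{hodge}
With $x^a_n=-\ii p^a_n$,
$$\mathbf H=\sum_{\vec\nu}q^{\frac12\sum_a\kappa_{\nu^a}w_{a+1}/w_a}\,\cW_{\nu^1\nu^2\nu^3}\prod_{a=1}^3s_{\nu^a}(p^a).$$
\end{theo}
This is \cite[Theorem 8.2]{LLLZ} together with Conjecture 8.3 there, which follows from \cite{MOOP} and is proved directly in \cite{NT}. Differentiating a series in $x$ and setting $x=0$ is the same as taking a Hall pairing, according to the rule
\begin{equation}\label{dict}
\partial/\partial x_n\ \longleftrightarrow\ \ii p_n/n.
\end{equation}

\subsection{Discs and Edges}
Throughout, $X$ is a smooth quasi-projective toric Calabi-Yau threefold covered by toric charts $\CC^3$. Let $\Omega$ be its toric volume form and $T\cong(\CC^*)^2$ the subtorus preserving $\Omega$. The \emph{vertices} are the fixed points, and the \emph{edges} are the closures of the one-dimensional orbits of $(\CC^*)^3$.

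We orient the weight lattice of $T$. The condition $w_1\wedge w_2>0$ then orders the three weights at each vertex cyclically. For an oriented compact edge $e$ we label the weights at its initial vertex so that $w_1$ is tangent to $e$. Its normal bundle is $L_2\oplus L_3$, with degrees $n_e-1$ and $-n_e-1$. At the other end the first two weights are $w_1'=-w_1$ and $w_2'=-w_2+n_ew_1$.

For a vector bundle $V$ on a pointed nodal curve $\Si$, put
$$\TT(\Si,V)=R\Gamma(\Si,V)+T_\Si\mathfrak M,$$
where $\mathfrak M$ is the stack of prestable pointed curves. For $V=f^*TX$ this is the virtual tangent space at the map $f$.

A \emph{disc} of degree $n$ along the first axis of $\CC^3$ is the map $z\mapsto(z^n,0,0)$. We compactify its domain by a marked point $\infty$. Given $k\in\ZZ$, we extend the pullback of $T\CC^3$ across $\infty$ by the frame
\begin{equation}\label{frame}
z^n\partial_1,\qquad z^k\partial_2,\qquad z^{-n-k}\partial_3.
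\end{equation}
Its weights are $0,\xi,-\xi$, where $\xi=w_2-kw_1/n$. The form $\Omega$ still trivializes the determinant.

\begin{lemm}\label{disc}
{\rm(a)} Consider the connected $T$-fixed maps of genus $g$ to $\CC^3$ whose noncontracted components are labeled discs with data $(n_j,k_j)$ and degrees $\vec\mu$. Their localization contribution, the integral of $1/e_T(\TT^{\rm mov})$, is
$$H_{g,\vec\mu}\prod_j(-1)^{k_j+n_j-1}/\xi_j.$$
{\rm(b)} In the localization formula for $X$, the covers of $e$ act on the series $\mathbf H$ at its two ends by the operator $\exp\sum_n(-1)^{nn_e}n\,\partial_{x_n}\partial_{x'_n}$. In the Schur basis this assigns partitions $\nu,\nu^t$ to the two ends. Including the framing factors of Theorem \ref{hodge}, their weight is $(-1)^{(n_e+1)|\nu|}q^{n_e\kappa_\nu/2}$.
\end{lemm}

\begin{proof}
This is the calculation of \cite[Sections 6, 7]{LLLZ}, which we repeat to fix the signs. Put $\omega=w_1/n$. For a single disc, $R\Gamma(V)$ has weights $c\omega$ for $0\le c\le n$ and $w_2-c\omega$ for $0\le c\le k$, minus the weights $w_3+c\omega$ for $0<c<n+k$. A reversed range counts negatively. Automorphisms of $(\PP^1,\infty)$ remove $0$ and $\omega$. Hence
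$$1/e_T(\TT^{\rm mov})=(-1)^{k+n-1}D_n/(n\xi).$$
Deck transformations give $1/n$. Attaching the disc to a contracted curve gives $w_1w_2w_3/\bigl(\omega(\omega-\psi)\bigr)$, and that curve gives $\prod_a\Lambda_g^\vee(w_a)/w_a$. The product is (a).

A cover of $e$ consists of a disc with $k=0$ and a disc with $k'=-nn_e$, so $\xi'=-\xi$. Its space $\TT$ is the sum of those of the discs, minus the weights $\pm\xi$. It has $n$ deck transformations instead of $n^2$. Gluing therefore multiplies by $-n\xi^2$, and (a) gives the operator in (b). By \eqref{dict} and the dual Cauchy identity, it is the pairing with $\sum(-1)^{(n_e+1)|\nu|}s_\nu(p)s_{\nu^t}(p')$. Finally $w_2/w_1-w_2'/w_1'=n_e$.
\end{proof}

\section{Real Toric Calabi-Yau Threefolds}\label{sec:toric}

Let $\phi$ be an anti-holomorphic involution of $X$ normalizing $(\CC^*)^3$. It induces an involution $\iota$ of the fan, and hence a toric automorphism of $X$, also written $\iota$. \emph{We assume $\iota\ne1$.} Let $S$ be the largest compact subtorus of $T$ that $\iota$ inverts. It commutes with $\phi$, so the $S$-weights at $\phi(v)$ are the negatives of those at $v$.

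We scale $\Omega$ so that $\phi^*\Omega=\overline\Omega$. This orients the three-manifold $X^\phi$, on which we fix any spin structure.

\subsection{Half-Turns}
We call $\phi$ a \emph{half-turn} if $\dim S=2$. Then no vertex is fixed. At most one edge is invariant, and we call it \emph{central}. It is compact and has $n_e=0$. All other edges are called \emph{free}.

\subsection{Reflections}
We call $\phi$ a \emph{reflection} if $S$ is a circle. Let $A\cong\CC^*$ be its complexification.

\begin{lemm}
There is a moment map $h$ for $S$ such that $h\circ\phi=-h$, and a torus orbit meets $h^{-1}(0)$ if and only if it is $\phi$-invariant.
\end{lemm}
\begin{proof}
Take the K\"ahler form of an equivariant projective embedding, and average it so that $\phi$ reverses it. Normalize the moment map $\mathsf m$ of $U(1)^3$ by $\mathsf m\circ\phi=\iota^*\mathsf m$. For a ray generator $\varrho$, the function $\langle\mathsf m,\varrho\rangle$ is minimal exactly on the divisor of $\varrho$, and the minima for $\varrho$ and $\iota\varrho$ agree. If $\iota\varrho\neq\varrho$, the two functions differ by a nonzero multiple of $h$. So a point of $h^{-1}(0)$ that lies on one divisor lies on both. The converse holds because orbits are connected.
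\end{proof}

A vertex is \emph{upper}, \emph{real} or \emph{lower} according to the sign of $h$. The $A$-weights at a real vertex are $1,-1,0$. We distinguish four kinds of edges.
\begin{itemize}
\item An \emph{axial} edge lies in $h^{-1}(0)$ and is fixed pointwise by $A$. If it is compact, its normal bundle is $\cO(-1)^{\oplus2}$, since $\phi$ exchanges the summands.
\item A \emph{crossing} edge joins an upper vertex to its conjugate.
\item A \emph{slanted} edge is a non-axial edge at a real vertex.
\item All other edges are \emph{free}.
\end{itemize}
The \emph{cut edges} are the crossing edges and the compact upper slanted edges, oriented downwards. For a cut edge put
$$m_e=\bigl|w_1|_A\bigr|,\qquad\tau_e=(w_2/w_1)|_A.$$
A crossing edge has $2\tau_e=\deg L_2$. Since $A$ acts effectively, either $m_e=1$ and $\tau_e\in\ZZ$, or $m_e=2$ and $\tau_e\in\frac12+\ZZ$. A slanted edge has $m_e=1$. For such an edge we put $\delta_e=1$ if $L_2$ is tangent to the axial edge at the real vertex, and $\delta_e=-1$ if $L_3$ is.

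\subsection{The Quotient Surface}\label{sec:M}
Let $X_\pm=A\cdot\{\pm h>0\}$, and let $X_0$ be the union of the $\phi$-invariant affine toric charts. These toric open sets cover $X$, and $X_+\cap X_-\subset X_0$. Put
$$U=X_+\cap X_0,\qquad M=[U/A].$$
The coarse space of $M$ is the toric surface $X_0/\!/A$. Near a real vertex this is the identification $\{z_1\ne0\}/A\cong\CC^2$ given by $(z_1z_2,z_3)$. Axial edges embed in $M$ as toric curves. The automorphism $\iota$ acts trivially on $X_0/\!/A$, and $\phi$ preserves each of its toric curves.

The $T$-fixed points of $M$ correspond to the crossing edges and the upper slanted edges. At a cut edge the tangent weights are $\pm\xi_e$, where $\xi_e=w_2-\tau_ew_1$ belongs to the direction $L_2$. Each $\xi_e$ vanishes on $A$, we have $w_1\wedge\xi_e>0$, and $w_1|_A$ has the same sign for all cut edges. Therefore
\begin{equation}\label{positive}
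\text{the $\xi_e$ are positive multiples of a single weight.}
\end{equation}

\section{Definition of Real Gromov-Witten Invariants}\label{sec:def}

\subsection{Virtual Classes}\label{sec:vir}
As in \cite{GP}, our moduli stacks $\cM$ embed equivariantly in smooth stacks, with ideal $I$ say, and their obstruction theories are given by surjections $E^\vee\to I/I^2$ from vector bundles. Extend $E$ to a $C^\infty$ bundle on a neighborhood $\mathcal U$ of $\cM$. By a partition of unity, lift the surjection to a section $\mathsf s$ of $E$ with coefficients in $I\cdot C^\infty$. After shrinking $\mathcal U$ its zero set is $\cM$, and its localized Euler class is the usual virtual class (compare \cite{Sie}). The lifts form a convex set, so we may take $\mathsf s$ invariant under $S$ and $\phi$.

The stack $\cM^\phi$ of real objects is the zero set of $(\mathcal U^\phi,E^\phi,\mathsf s)$. We define its virtual class as the localized Euler class of this chart, with coefficients in the orientation sheaf. Any two charts become homotopic after stabilization, so the class is well defined. This is the global form of the invariant Kuranishi structures of \cite{GZ1}.

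Three properties follow directly from the charts. The Atiyah-Bott formula for the pullback of the Thom class gives virtual localization for $S$. The class of a fiber product over a smooth stack is the Gysin pullback of the product class. For $\cM\times\overline\cM$ with the exchange of factors, we recover the complex class of $\cM$.

\subsection{Orientations}
A \emph{real curve} $(\Si,\sigma)$ is a possibly disconnected nodal curve with an anti-holomorphic involution. It is a disjoint union of connected real curves and of \emph{doublets} $\Si_1\sqcup\overline\Si_1$. We write $\chi=\chi(\cO_\Si)$. Marked points come in conjugate pairs, and one point of each pair is preferred.

An \emph{$SL_3$-bundle} on $\Si$ is a rank three bundle $V$ with a conjugation, a real trivialization of $\det V$, and a spin structure on $V^\sigma\to\Si^\sigma$. Let $\TT^\sigma$ be the real part of $\TT(\Si,V)$. If $\tilde\Si$ normalizes two conjugate nodes $y\neq\sigma y$, and $y',y''$ are the branches at $y$, then
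\begin{equation}\label{norm}
\TT(\Si,V)^\sigma=\TT(\tilde\Si;y',y'',V)^\sigma+T_{y'}\otimes T_{y''}-V_y.
\end{equation}
Replacing $y$ by $\sigma y$ conjugates six complex lines, so it does not affect orientations.

\begin{prop}\label{orient}
There are a constant $\zeta\in\{1,\ii\}$ and a rule assigning to each $(\Si,V)$ an element $o$, equal to $\zeta^\chi$ times an orientation of $\TT^\sigma$, with these properties.
\begin{enumerate}
\item It is continuous in families and multiplicative in disjoint unions.
\item On an unpointed doublet it is the complex orientation of either half.
\item A marked pair adds the complex orientation of the tangent line at the preferred point.
\item It is compatible with \eqref{norm}.
\end{enumerate}
\end{prop}

\begin{proof}
We take (3) as a definition. For unpointed curves $\TT$ has rank zero, so (2) is unambiguous and the order of factors in (1) is irrelevant.

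The spin structure trivializes $V^\sigma$ over the graph $\Si^\sigma$. Since $SL_3(\CC)$ is 2-connected, this extends to a real trivialization of $V$, uniquely up to homotopy. So we may assume $V=\cO^3$. Then $\TT^\sigma$ is orientable over the stack of connected real curves of genus $g$, by \cite[Theorem 1.3]{GZ1} applied to a point.

That stack is connected, also with marked pairs. Indeed, an oval is removed by shrinking it to an isolated real node and smoothing the other way, and the smooth curves without real points have a single topological type. Let $P_g$ be the complex line spanned by a global orientation. By connectedness, \eqref{norm} gives well-defined operations:
\begin{center}
\begin{tabular}{ll}
$c:P_g\to P_{g+2}$&gluing a connected curve to itself,\\
$b:P_g\otimes P_{g'}\to P_{g+g'+1}$&joining two connected curves,\\
$a_k:P_g\to P_{g+2k}$&attaching a doublet with halves of genus $k$,\\
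$d_k\in P_{2k+1}$&joining the two halves of such a doublet.
\end{tabular}
\end{center}
The remaining gluings produce doublets and preserve complex orientations.

The order in which nodes are normalized does not matter. Hence $b$ commutes with $c$. Rational nodal doublets give $a_k=c^ka_0$ and $d_k=c^kd_0$. A chain of two spheres gives $a_0^2=a_0$, so $a_0=1$. Attaching a doublet before joining its halves gives $b(d_0,\cdot)=ca_0=c$.

Choose $o_0\in P_0$ with $b(o_0,o_0)=d_0$. It is $1$ or $\ii$ times an orientation. Put $o_{2k}=c^ko_0$ and $o_{2k+1}=c^kd_0$. By the relations above, all four operations preserve this system.
\end{proof}

Proposition \ref{crosscap} will show that $\zeta=\ii$. Thus $\ii^\chi o$ is an orientation. On connected curves it agrees with that of \cite{GZ1} up to a sign depending only on the genus, because both come from the same trivialization of $V$ and an element of $P_g$.

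\subsection{The Partition Function}
Let $\cM_{\chi,\beta}$ be the stack of possibly disconnected stable maps to $X$ of class $\beta$ that are nonconstant on each connected component. Call $\beta$ \emph{admissible} if $\cM_{\chi,\beta}^S$ is compact for all $\chi$. This is the condition under which localization defines invariants. It holds for all half-turns, and whenever the moduli spaces are compact. Effective summands of an admissible class are admissible, and we work modulo the $Q^\beta$ with $\beta$ not admissible.

\begin{defi}
Let $\cF_{\chi,\beta}=(\cM^S_{\chi,\beta})^\phi$, and let $N$ be the moving part of $\TT$. Using $o$, define
$$Z=\sum_{\chi,\beta}u^{-\chi}Q^\beta\int_{[\cF_{\chi,\beta}]\vir}\frac1{e_S(N^\sigma)}.$$
\end{defi}
Separating doublets from connected curves gives
\begin{equation}\label{log}
\log Z=\frac12\sum_{g,\beta}u^{2g-2}N_{g,\beta}\,Q^{\beta+\iota\beta}+\sum_{g,\beta}\hbar^{g-1}N^\RR_{g,\beta}\,Q^\beta.
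\end{equation}
Here $N_{g,\beta}$ are the complex invariants, and $N^\RR_{g,\beta}$ are the \emph{real Gromov-Witten invariants} for the orientation $\ii^\chi o$. If the moduli space is compact, $N^\RR_{g,\beta}$ is the degree of its real virtual class.

Let $e$ be a central edge, a compact axial edge, or a crossing edge with $m_e=2$. Its embedding is an isolated $S$-fixed real map. Let $\ep_e$ be its contribution to $N^\RR_{0,[e]}$. The proof will show that $\ep_e=\pm1$.

A \emph{labeling} assigns partitions $\nu^e$ to the oriented edges, with $\nu^{-e}=(\nu^e)^t$, and with $\nu^e=\emptyset$ if $e$ is not compact. It is \emph{symmetric} if $\nu^{\phi e}=\nu^e$ for a half-turn, or $\nu^{\phi e}=(\nu^e)^t$ for a reflection. Its class is $\beta(\vec\nu)=\sum|\nu^e|[e]$, summed over all unoriented edges. Let $\cW_v$ be the topological vertex of the outgoing partitions at $v$, in cyclic order. With $\nu=\nu^e$, define
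$$\cE_e=\begin{cases}
(-1)^{(n_e+1)|\nu|}q^{n_e\kappa_\nu/2}&e\text{ free},\\
\ep_e^{|\nu|}(-1)^{(|\nu|-r(\nu))/2}&e\text{ central},\\
\ep_e^{|\nu|}(-1)^{(|\nu|-r(\nu))/2}\,s_\nu(q^\rho)&e\text{ axial},\\
(-1)^{\tau_e|\nu|}q^{\tau_e\kappa_\nu/2}&e\text{ cut},\ m_e=1,\\
\ep_e^{|\nu|}(-1)^{\mathsf n(\nu)}q^{\tau_e\kappa_\nu/2}&e\text{ cut},\ m_e=2.
\end{cases}$$
At a real vertex $v$ with upper slanted edge $e$ and axial edge $C$, put $\cR_v=\cR^{\delta_e}_{\nu^e\nu^C}$. If $e$ is not compact, put $\cR_v=1$.

\begin{theo}[real vertex formula]\label{main}
For every $(X,\phi)$ with $\iota\ne1$ and every spin structure on $X^\phi$,
$$Z=\sum_{\vec\nu\ \mathrm{symmetric}}Q^{\beta(\vec\nu)}\prod_{v\ \mathrm{nonreal}}\cW_v\prod_{v\ \mathrm{real}}\cR_v\prod_{e\ \mathrm{compact}}\cE_e.$$
The products contain one vertex or edge from each $\phi$-orbit, the upper one in the case of a reflection.
\end{theo}

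These are the rules of \cite[Sections 3.2, 3.3]{KPW}, where $\cR^+$ and $\cR^-$ appear as the straight and the twisted vertex. We have moved the factors $\sqrt{s_\nu(q^\rho)}$ and the framings to the edges. The theorem also fixes the signs of the square roots of the K\"ahler parameters, which are left free there.

\section{Half-Turns and the Crosscap}\label{sec:half}

Let $\phi$ be a half-turn. All nodes and contracted components of an $S$-fixed map lie over vertices, so they come in conjugate pairs. Normalize all nodes. The result consists of doublets and of real covers of the central edge. By Proposition \ref{orient}, each doublet and each pair of nodes contributes the complex localization factor of one member. These factors are unchanged by $w\mapsto-w$, so either member will do. We obtain one series $\mathbf H$ for each pair of vertices, and the operator of Lemma \ref{disc}(b) for each pair of free edges.

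Let $e$ be central, with chosen vertex $v$. Each cover of $e$ has one disc at $v$, so $\sigma$ induces an involution on these discs. Two discs that it exchanges are glued as in Lemma \ref{disc}(b), with $n_e=0$. A disc that it fixes belongs to a real cover. For such a cover $1/e_T(\TT)=\pm(D_n/n)^2$, hence $1/e_S(\TT^\sigma)=\pm D_n/n$. Summing over real structures gives a constant $b_n$ times the factor of a disc. So $e$ acts by $\exp\sum_n(b_n\partial_{x_n}+\frac n2\partial_{x_n}^2)$, which is the pairing with
$$B'=\exp\sum_n\Bigl(\frac{\ii b_np_n}n-\frac{p_n^2}{2n}\Bigr).$$
For $n=1$ there is a single real structure, so $b_1=\pm\zeta$ and $\ii b_1=\ep_e$.

\begin{prop}\label{crosscap}
We have $\zeta=\ii$, $\ep_e=\pm1$ and $B'=B_{\ep_e}$.
\end{prop}
\begin{proof}
The $b_n$ do not change if we replace $X$ by the union of the two charts at the ends of $e$, which is the conifold $\cO_{\PP^1}(-1)^{\oplus2}$. With $\tau=w_2/w_1$, Theorem \ref{hodge} gives
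\begin{equation}\label{conifold}
Z=\langle B',\Theta_\tau\rangle,\qquad\Theta_\tau=\sum_\nu Q^{|\nu|}q^{\tau\kappa_\nu/2}s_\nu(q^\rho)\,s_\nu.
\end{equation}
The moduli spaces are compact of virtual dimension zero, so $Z$ is independent of $\tau$. The functions $q^{\tau\kappa/2}$ for distinct $\kappa$ are linearly independent over $\CC(\!(\hbar)\!)$. The partitions of $2$ have $\kappa=\pm2$, so the degree two part of $B'$ vanishes. Its $p_1^2$ coefficient gives $(\ii b_1)^2=1$, which proves the first two claims.

By \eqref{L3}, $B_{\ep_e}$ involves only partitions with $\kappa_\nu=0$. Thus $\langle B'-B_{\ep_e},\Theta_\tau\rangle$ is independent of $\tau$. If $B'\ne B_{\ep_e}$, the lowest term of the difference is a nonzero multiple of some $p_n$ with $n\ge2$. But $p_n$ is the alternating sum of the hook Schur functions of size $n$, and these have distinct values of $\kappa$. So $\langle p_n,\Theta_\tau\rangle$ depends on $\tau$, a contradiction.
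\end{proof}

Theorem \ref{hodge}, Lemma \ref{disc}(b) and \eqref{L3} now give Theorem \ref{main} for half-turns.

\section{Cutting Invariant Maps}\label{sec:cut}

From now on $\phi$ is a reflection.

\subsection{Upper Halves and Middle Pieces}
Let $f:\Si\to X$ be an $A$-fixed stable map. A finite cover of $A$ acts on $\Si$. Each irreducible component maps into $X^A$, or covers an orbit closure with branching only at the two ends. Hence $f^{-1}(U)$ is a disjoint union of \emph{cylinders} $\CC^*$, one for each circle of $f^{-1}\{h=c\}$, where $c>0$ is small. A cylinder that covers $n$ times an orbit with stabilizer of order $m$ is said to have \emph{degree} $d=n/m$. The number and degrees of the cylinders are locally constant in families.

Let $M_d$ be the smooth stack of cylinders of degree $d$ in $U$. For $d\in\ZZ$ it is a $\mu_d$-gerbe over $M$. For $d\in\frac12+\ZZ$ it consists of one copy of $B\mu_{2d}$ for each cut edge with $m_e=2$. In both cases the point over $e$ has $n=m_ed$ automorphisms.

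The \emph{upper half} and the \emph{middle piece} of $f$ are its restrictions to $f^{-1}(X_+)$ and $f^{-1}(X_0)$. Filling the punctures by marked points, called \emph{ends}, gives curves $\Si_+$ and $\Si_0$. We extend $f^*TX$ across the two ends that belong to a cylinder by a single frame:
\begin{itemize}
\item for $d\in\ZZ$, a basis of the invariant sections over the cylinder;
\item for $d\notin\ZZ$, the frame \eqref{frame} with $k=\lfloor n\tau_e\rfloor$, whose weight is $\xi|_A=w_1/2n\ne0$.
\end{itemize}
Over a cut edge the first frame is also \eqref{frame} with $k=\lfloor n\tau_e\rfloor$. At the lower ends of $\Si_0$ we use the conjugate rule. The extended bundles have trivial determinant. Let $\TT_+,\TT_0$ be the resulting spaces $\TT$, and $N_+,N_0$ their moving parts.

Let $\cH$ be the stack of upper halves and $\cP$ the stack of real middle pieces, with labeled ends. In $\cP$ the upper ends are the preferred ones. These stacks consist of $A$-fixed relative stable maps, with unexpanded target, to the cuts of $X$ along $h=\pm c$. Their obstruction theories are the invariant parts of the deformation complexes of the punctured maps. Polar parts at an end have nonzero weights, so these invariant parts are the fixed parts of $\TT_+$ and $\TT_0^\sigma$.

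\begin{prop}\label{cut}
The stack $\cF$ of real $S$-fixed maps with labeled cylinders of degrees $d_1,\dots,d_\ell$ is the fiber product of $\cH$ and $\cP$ over $\prod M_{d_j}$. If $\Delta$ denotes the diagonal of this product, then
$$\frac{[\cF]\vir}{e_S(N^\sigma)}=\prod_{d_j\notin\ZZ}(-\xi_j^2)\cdot\Delta^!\Bigl(\frac{[\cH]\vir}{e_S(N_+)}\times\frac{[\cP]\vir}{e_S(N_0^\sigma)}\Bigr),$$
where $\cH$ has its complex orientation and $\cF,\cP$ carry $o$.
\end{prop}

\begin{proof}
Maps glue along open sets, and the part of a real map over $X_-$ is conjugate to the part over $X_+$. This gives the fiber product.

Apply the Mayer-Vietoris sequence of this open cover to the complex $T_\Si\to f^*TX$. On a cylinder the complex is the normal bundle, and its invariant sections form the tangent space of $M_d$. So the invariant part of the sequence identifies the obstruction theory of $\cF$ with that of the fiber product.

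It remains to compare moving parts and orientations. Stretch the domain along the circles $f^{-1}\{h=\pm c\}$, and extend the bundle over the inserted necks by the chosen frames. This is canonical in families. It gives an equivariant homotopy of real curves with $SL_3$-bundles over $\cF$, which leaves the real loci unchanged. It ends at the nodal union $\Si_+\cup\Si_0\cup\overline\Si_+$. By Proposition \ref{orient} we get an isomorphism of oriented equivariant virtual bundles
$$\TT^\sigma\cong\TT_++\TT_0^\sigma+\sum_j\bigl(T_{y_j'}\otimes T_{y_j''}-V_{y_j}\bigr).$$
The line $T_{y'_j}\otimes T_{y''_j}$ is trivial and cancels the direction of the orbit in $V_{y_j}$. The rest of $V_{y_j}$ is $TM_{d_j}$ if $d_j\in\ZZ$, and has the moving weights $\pm\xi_j$ otherwise. The invariant part of the Mayer-Vietoris complex does not depend on the neck lengths. So on fixed parts this isomorphism is the one found above, and its moving part gives the formula.
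\end{proof}

\subsection{The Class of the Upper Halves}
An upper half $f_+$ can be doubled. Since $\iota$ acts trivially on $X_0/\!/A$, the ends of $f_+$ and of $\iota\circ f_+$ lie over the same points, and we join them along orbits, broken at axial edges where necessary. Let $\beta_+$ be the class of the double. It is locally constant on $\cH$. The maps $\phi$ and $\iota$ permute the torus orbits in the same way. So a real map with upper half $f_+$ has class $\beta_+$ plus the class of its components over axial edges.

Let $K\subset M$ be the union of the points given by cut edges and of the toric curves that join two such points. Let $K_d\subset M_d$ be its preimage.

\begin{lemm}
For fixed discrete data with $\beta_+$ admissible, $\cH$ is proper and $\ev(\cH)\subset\prod K_{d_j}$.
\end{lemm}
\begin{proof}
Double a family over a punctured curve, after a base change. By admissibility the doubles have a limit, and its upper half is the limit of the family.

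The whole torus $T$ acts on $\cH$. So the image of each end in $M$ is compact and $T$-invariant. The $T$-orbits in the open torus of $M$ are closed and noncompact, being nonzero fibers of the function $z_1z_2z_3$. Hence the image consists of fixed points and compact toric curves. Each fixed point in it is the end of a $T$-fixed upper half, so it comes from a cut edge.
\end{proof}

Summing over the remaining discrete data, define
$$\Psi_{d_1\dots d_\ell}=\sum u^{\ell-2\chi(\cO_{\Si_+})}Q^{\beta_+}\ev_*\frac{[\cH]\vir}{e_S(N_+)}.$$
Its coefficients lie in $\bigotimes_jH_*(K_{d_j})$, over the field of rational functions of the $S$-weight.

For a cut edge $e$ and $n=m_ed$ we define a functional $\theta_{e,n}$ on $H_*(K_d)$. If $d\notin\ZZ$, it is $\xi$ times the degree on the component over $e$. If $d\in\ZZ$, it vanishes on points and on toric curves that miss $e$. On a toric curve with tangent weight $\pm\xi_e$ at $e$, it is $\pm1/n$. Put
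$$Z_+=\sum_{\vec\nu}Q^{\beta(\vec\nu)}\prod_{v\ \mathrm{upper}}\cW_v\prod_{e\ \mathrm{upper\ free}}\cE_e\prod_{e\ \mathrm{cut}}q^{\tau_e\kappa_{\nu^e}/2}s_{\nu^e}(p^e),$$
summed over the symmetric labelings that are empty on the axial edges.

\begin{prop}\label{upper}
Applying a product of the $\theta_{e,n}$ to $\Psi$ is the same as pairing with $Z_+$, according to the rule
\begin{equation}\label{dict2}
\theta_{e,n}\ \longleftrightarrow\ (-1)^{\lfloor n\tau_e\rfloor+n-1}\,\ii p^e_n/n.
\end{equation}
\end{prop}
\begin{proof}
The weights of $N_+$ do not vanish on $A$. So $\Psi$ has a $T$-equivariant lift that is a combination of products of fixed points and toric curves, with coefficients regular at the generic point of $\mathrm{Lie}\,A$.

Take the contribution of a fixed point $(e_1,\dots,e_\ell)$ to the degree of this lift, multiply it by $\prod\xi_j$, and restrict to $\mathrm{Lie}\,A$. In a factor with $d\in\ZZ$, a point gives a multiple of $\xi_e$, which restricts to zero. A toric curve through $e$ gives $\pm1/n$. The result is therefore $(\bigotimes_j\theta_{e_j,n_j})\Psi$.

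Now compute the same contribution by $T$-localization on $\cH$. By Lemma \ref{disc}, after multiplication by $\prod\xi_j$ it is obtained by applying $\prod_j(-1)^{k_j+n_j-1}\partial/\partial x^{e_j}_{n_j}$ to the series $\mathbf H$ of the upper vertices, glued along the free edges. By Theorem \ref{hodge}, the glued series restricts to $Z_+$ on $\mathrm{Lie}\,A$. It remains to use \eqref{dict}.
\end{proof}

\begin{coro}\label{relation}
For an integer $d\ge1$ put
$$\pi_d=\sum_{e\ \mathrm{cut}}(-1)^{m_ed(\tau_e+1)-1}\,p^e_{m_ed}.$$
Then $\langle\pi_dG,Z_+\rangle=0$ for every series $G$.
\end{coro}
\begin{proof}
The tangent weights at the two ends of a compact toric curve have opposite signs. By \eqref{positive}, $\sum_em_ed\,\theta_{e,m_ed}=0$.
\end{proof}

\section{Contributions of the Middle Pieces}\label{sec:middle}

Let $\cP$ parametrize middle pieces that are connected or doublets, with fixed discrete data and $r$ upper ends. Its evaluation map is proper. For $\alpha_j\in H_*(K_{d_j})$ with Poincar\'e duals $\gamma_j\in H^*_c(M_{d_j})$, put
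$$I_\cP(\alpha_1,\dots,\alpha_r)=\prod_{d_j\notin\ZZ}(-\xi_j^2)\int_{[\cP]\vir}\frac{\prod_j\ev_j^*\gamma_j}{e_S(N_0^\sigma)}.$$
We shall see that $I_\cP$ is a polynomial in the $\theta_{e,n}$, and we rewrite it by \eqref{dict2}. Proposition \ref{cut} and the multiplicativity of $o$ then give
\begin{equation}\label{ZB}
Z=\langle B,Z_+\rangle,\qquad B=\exp\sum_\cP\frac1{r!}\,u^{r-\chi(\cO_{\Si_0})}Q^{\beta_0}I_\cP,
\end{equation}
where $\beta_0$ is the class of the components over axial edges.

A connected complex middle piece is a \emph{tube} if it has genus zero, has $\beta_0=0$, and has just one upper and one lower end, of equal degree. A tube is a cylinder or a pair of discs meeting on an axial edge. Every other connected piece lies over a single axial edge $C\subset M$.

\subsection{Tubes}
\begin{lemm}\label{doublets}
Doublets of tubes contribute $\sum_{e,n}\pm(p_n^e)^2/2n$ to $\log B$. The sign is $+$ if $m_e$ divides $n$, and $-$ otherwise.
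\end{lemm}
\begin{proof}
We parametrize a doublet by its first tube. The second preferred point is the conjugate of the lower end of that tube. By Proposition \ref{orient}(2),(3), $o$ is minus the complex orientation.

Let $d\in\ZZ$. Near a nodal tube, the tubes of degree $d$ are the maps $(x^d,y^d,z_3)$ from the curves $xy=t$. So they form an irreducible surface, which maps isomorphically to $M_d$ away from the axial edges. There the obstructions vanish and $N_0=0$. Hence $1/e_S(N_0)$ is $1$ plus classes of positive degree, and only $\gamma_1,\gamma_2\in H^2_c$ contribute.

The involution $\phi$ preserves the orientation of $M$ and reverses that of each toric curve. Thus $\phi^*\gamma_2=-\gamma_2$, and
$$I_\cP=-\int_{M_d}\gamma_1\,\phi^*\gamma_2=\alpha_1\cdot\alpha_2=-\sum_en\,\theta_{e,n}(\alpha_1)\,\theta_{e,n}(\alpha_2),\qquad n=m_ed.$$
The last equality is localization on $M_d$. By \eqref{dict2}, $\frac12I_\cP$ becomes $\sum_e(p^e_n)^2/2n$.

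Let $d\notin\ZZ$. Then $\cP=B\mu_n$ for each $e$ with $m_e=2$, and $\gamma_j=n\deg\alpha_j$. The extension of $L_2$ has weights $\xi$ and $-\xi$ at the upper and lower ends, and the tangent weight of the tube at the upper end is $2\xi$. So the extended bundle is $\cO\oplus\cO(1)\oplus\cO(-1)$, and $e_S(N_0)=-\xi^2$. Therefore
$$I_\cP=-\frac{(-\xi^2)^2}{-\xi^2}\,n\deg\alpha_1\deg\alpha_2=n\,\theta_{e,n}(\alpha_1)\,\theta_{e,n}(\alpha_2),$$
and $\frac12I_\cP$ becomes $-(p_n^e)^2/2n$.
\end{proof}

\begin{lemm}\label{realtubes}
Connected real tubes contribute $\sum_{m_e=2}\ep_e\sum_{n\odd}p^e_n/n$ to $\log B$, and $\ep_e=\pm1$.
\end{lemm}
\begin{proof}
Let $d\in\ZZ$. Then $\cP$ has real virtual dimension two, so only $\gamma\in H^2_c$ can contribute. On coarse spaces $\phi\circ\ev=\ev$. Since $\phi^*\gamma=-\gamma$, we get $\ev^*\gamma=0$.

Let $d\notin\ZZ$. The previous proof gives $e_S(N_0^\sigma)=\pm\xi$, so $I_\cP=c_n\theta_{e,n}$ for a constant $c_n$. This constant depends only on the chart $\CC^*\times\CC^2$ of $e$, with $\phi$, $\Omega$ and the spin structure.

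Let $\varrho_2,\varrho_3$ generate the cone of $e$, and let $\varrho$ be the third generator at the upper vertex. Adding multiples of $\varrho_2-\varrho_3$ to $\varrho$ changes $\tau_e$ by any integer. Choose $\varrho$ so that $\tau_e$ becomes $-\frac12$. The new cone and its image under $\iota$ define a real conifold $Y$. It contains the chart of $e$, which in turn contains all of $Y^\phi$. So $Y$ has the same constants $c_n$. If $\tau_e=j-\frac12$ on $X$, the signs in \eqref{dict2} for $X$ and $Y$ differ by $(-1)^j$ for every odd $n$. Hence it suffices to treat $Y$.

On $Y$ we have $Z_+=\Theta_{-1/2}$, and Corollary \ref{relation} shows that this series does not involve the even power sums. There are no axial edges. By \eqref{ZB} and Lemma \ref{doublets},
$$Z=\Bigl\langle\exp\sum_{n\odd}\Bigl(\frac{c'_np_n}n-\frac{p_n^2}{2n}\Bigr),\Theta_{-1/2}\Bigr\rangle$$
for constants $c'_n$.

Now $Y=\cO(-1)\otimes\CC^2$, and $\phi$ is the product of a conjugation of $\cO(-1)$ with the standard one of $\CC^2$. For the toric structure given by the basis $(1,\pm\ii)$ of $\CC^2$, the same involution is a half-turn. The moduli spaces are compact, so $Z$ does not depend on the torus. By \eqref{conifold} and Proposition \ref{crosscap}, $Z=\langle B_\ep,\Theta_{-1/2}\rangle$ for some $\ep=\pm1$.

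Suppose that $n$ is the least odd number with $c_n'\ne\ep$. The coefficients of $Q^n$ in the two expressions give $\langle p_n,\Theta_{-1/2}\rangle=0$. But the genus zero term of this pairing is a nonzero multiple of $\prod_{c=1}^{n-1}(c-\frac n2)$, which does not vanish for odd $n$. So $c'_n=\ep$ for all odd $n$.

Thus on $X$ the coefficient of $p^e_n/n$ is a sign independent of the odd number $n$. For $n=1$ it is the contribution of the embedding of $e$, which is $\ep_e$.
\end{proof}

\subsection{Pieces over an Axial Edge}
For a cut edge with $m_e=1$, write $\tilde p^e_n=(-1)^{n\tau_e}p^e_n$.

\begin{prop}\label{axial}
The pieces over an axial edge $C$, other than tubes, contribute to $B$ the factor
$$\sum_{\nu=\nu^t}\ep_C^{|\nu|}(-1)^{\frac{|\nu|-r(\nu)}2}Q^{|\nu|[C]}s_\nu(q^\rho)\prod_e\exp\Bigl(\delta_e\sum_n\frac{p_n(q^{\nu+\rho})\,\tilde p^e_n}n\Bigr).$$
Here $e$ runs over the cut edges meeting $C$, and only $\nu=\emptyset$ occurs if $C$ is not compact.
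\end{prop}

\begin{proof}
All ends have integral degree and evaluate in $C$. For $\alpha\in H_*(K_n)$, the restriction of $\gamma$ to $C$ is a multiple $y_n(\alpha)$ of the class of a point. The preimage $C_n\subset M_n$ has degree $1/n$ over $C$ and tangent weight $\delta_e\xi_e$ at $e$. Localization gives
\begin{equation}\label{yn}
y_n(\alpha)=n\,(\alpha\cdot C_n)=-n\sum_e\delta_e\,\theta_{e,n}(\alpha).
\end{equation}
So we need the generating series of these pieces with a point of $C$ inserted at each upper end, where an end of degree $n$ is weighted by $y_n$.

Suppose that $C$ is compact. The pieces lie in the conifold neighborhood of $C$, and their moduli are compact. Choose a nonreal point $v'\in C$. Give the conifold the toric structure with vertices $v',\phi(v')$ and the same two summands $\cO(-1)$. Now $\phi$ is a half-turn with central edge $C$. Its torus $S'$ contains $S$ and acts on the stacks $\cP$. We insert the $S'$-equivariant class of $v'$ and localize.

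Only pieces with all upper ends over $v'$ contribute. Their lower ends lie over $\phi(v')$, so none of them contains a tube. At $v'$, let $w_1$ be the weight of the upward axis and $w_2$ that of $C$. An upper end is then a disc with $k=0$ and $\xi=w_2$. Its insertion $w_2$ cancels the factor $1/\xi$ in Lemma \ref{disc}(a). As in Section \ref{sec:half}, the series is $\mathbf H$ with $x^1_n=(-1)^{n-1}y_n$ and $x^3=0$, paired with $B_{\ep_C}$ in the second set of variables. By Theorem \ref{hodge} it equals
$$\sum_{\nu=\nu^t}\ep_C^{|\nu|}(-1)^{\frac{|\nu|-r(\nu)}2}Q^{|\nu|[C]}s_\nu(q^\rho)\sum_\lambda q^{\kappa_\lambda w_2/2w_1}s_\lambda(q^{\nu+\rho})\,s_\lambda(p^1).$$
Restriction to $S$ sets $w_2=0$. By \eqref{yn} and \eqref{dict2},
$$p^1_n=\ii(-1)^{n-1}y_n\ \longleftrightarrow\ \sum_e\delta_e\,\tilde p^e_n.$$
The Cauchy identity gives the stated factor.

If $C$ is not compact, every connected piece lies over a point of $C$. Represent the generator of $H^2_c(C)$ by a form supported near a nonreal point. Then only doublets with one half over this small neighborhood contribute. They are the same as in the compact case, where they give the term $\nu=\emptyset$.
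\end{proof}

\section{The Combinatorial Expression}\label{sec:comb}

\subsection{Proof of Theorem \ref{main}}
Only reflections remain. By Section \ref{sec:middle}, $Z=\langle B,Z_+\rangle$, where $B$ is the product of the axial factors with
$$\prod_{m_e=1}\exp\Bigl(\sum_n\frac{(\tilde p^e_n)^2}{2n}\Bigr)\prod_{m_e=2}\exp\Bigl(\sum_{n\odd}\frac{\ep_ep^e_n}n+\sum_n\frac{(-1)^n(p_n^e)^2}{2n}\Bigr).$$
For odd $d$ we have $\pi_d=\sum_{m_e=1}\tilde p^e_d+\sum_{m_e=2}p^e_{2d}$. By Corollary \ref{relation}, multiplying $B$ by $\exp\sum_{d\odd}\pi_d/d$ does not change $Z$. This single step affects all cut edges at once, which is why the sign rule is global.

After the multiplication, \eqref{L2} and \eqref{L1} turn the factor of a cut edge into
$$\sum_\nu\ep_e^{|\nu|}(-1)^{\mathsf n(\nu)}s_\nu(p^e)\quad(m_e=2),\qquad\sum_\eta s_\eta(\tilde p^e)\quad(m_e=1).$$
For a slanted edge we combine this with the exponential in Proposition \ref{axial}. By the skew Cauchy identity,
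$$\sum_\eta s_\eta(\tilde p)\cdot\exp\Bigl(\pm\sum_n\frac{p_n(q^{\nu+\rho})\,\tilde p_n}n\Bigr)=\sum_\lambda\cR^\pm_{\lambda\nu}\,s_\lambda(\tilde p).$$
For the lower sign we used that $p_n\mapsto-p_n$ sends $s_{\lambda/\eta}$ to $(-1)^{|\lambda|-|\eta|}s_{\lambda^t/\eta^t}$. Finally, $s_\lambda(\tilde p^e)=(-1)^{\tau_e|\lambda|}s_\lambda(p^e)$ and the Schur functions are orthonormal. Pairing with $Z_+$ gives the formula of Theorem \ref{main}. \qed

\begin{coro}
The numbers $N^\RR_{g,\beta}$ are independent of the equivariant parameters. They depend on $\phi$, $\Omega$ and the spin structure only through $\iota$ and the signs $\ep_e$. For each admissible $\beta$, the series $\sum_gN^\RR_{g,\beta}\hbar^{g-1}$ is the expansion of a rational function of $q^{1/2}$, with poles only at $0$, $\infty$ and roots of unity.
\end{coro}
\begin{proof}
The coefficients of $Z$ have these properties by Theorem \ref{main}. So does the first sum in \eqref{log}, by Theorem \ref{hodge} and Lemma \ref{disc}(b).
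\end{proof}

\subsection{Examples}
In the coordinates $[x+\ii y:x-\ii y:z]$, complex conjugation on local $\PP^2$ is a reflection. There is one real vertex, whose axial edge is a fiber, and one upper vertex. At the upper vertex we order the edges as slanted, fiber, crossing. Their weights are proportional to $1,-3,2$. So the slanted edge has $\tau_e=-3$ and $\delta_e=1$, and the crossing edge has $\tau_e=\frac12$. Absorbing $\ep_e$ in $Q$, Theorem \ref{main} becomes \eqref{P2}. Expanding and using \eqref{log}, we find
$$\sum_{g,d}N^\RR_{g,d}\,\hbar^{g-1}Q^d=\frac Q{[1]}+\Bigl(\frac1{3[3]}-\frac1{[1]}\Bigr)Q^3+\bigl(3+[1]^2\bigr)Q^4+O(Q^5).$$

Now compactify the axial edge to a $(-1,-1)$-curve $C$. This gives the flop of local $\mathbb F_1$, where the real vertex appears with a nonempty second partition. If $L$ is the class of a line, Theorem \ref{main} gives
$$\sum_{g,d}N^\RR_{g,\,dL+C}\,\hbar^{g-1}Q^d=\ep_C\Bigl(\frac{1-Q^2}{[1]}-Q^3\Bigr)+O(Q^4).$$

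\end{document}
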